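\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\renewcommand{\geq}{\geqslant}\renewcommand{\leq}{\leqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\divg}{div}
\begin{document}
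\title[Torus symmetry and the signature of Einstein $4$-manifolds]{Local torus
symmetry and the signature of spin Einstein $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Equality in the Hitchin--Thorpe inequality $2\chi\geq3|\tau|$ characterizes
scalar-flat selfdual Einstein metrics. In this paper, we show that for spin
manifolds the inequality is not even asymptotically sharp: every compact spin
Einstein $4$-manifold satisfies $\chi\leq C(2\chi-3|\tau|+1)+b_1$ with a
universal constant $C$. The proof is a study of the local torus symmetry of
the collapsed part of the manifold, using a conservation law for commuting
Killing fields and a Schwarz lemma for maps to the hyperbolic plane. As a
consequence, there are infinitely many homeomorphism types of simply connected
smooth $4$-manifolds which satisfy the strict Hitchin--Thorpe inequality, but
carry no Einstein metric in any smooth structure.
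\end{abstract}
\maketitle

\section{Introduction}

We show in this paper that a compact spin Einstein $4$-manifold with large
Euler characteristic and small first Betti number cannot be almost scalar-flat
and selfdual. The distance from this extreme case is measured by
\begin{equation}\label{HT}
2\chi\pm3\tau=\frac1{4\pi^2}\int_M\Bigl(2|W^\pm|^2+\frac{s^2}{24}\Bigr),
\end{equation}
where $\chi$ is the Euler characteristic, $\tau$ the signature and $s$ the
scalar curvature. This formula gives the inequality $2\chi\geq3|\tau|$ of
Thorpe~\cite{Th} and Hitchin~\cite{Hi}. The essential case is that of negative
scalar curvature.

\begin{thm}\label{main} For each $\eps>0$ there is a constant $C$ such that
every compact connected spin $4$-manifold $(M,g)$ with $\Ric=-3g$ satisfies
\[
|\tau(M)|\leq\eps\bigl(\chi(M)+b_1(M)\bigr)+C\bigl(\vol(M)+1\bigr).
\]
\end{thm}

Take $\eps=1/3$ and bound the volume by~\eqref{HT}. Since $|\tau|\leq16$ when
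$s\geq0$, by the Lichnerowicz formula, we obtain a topological statement.

\begin{thm}\label{top} There is a constant $C$ such that every compact
connected spin Einstein $4$-manifold satisfies
\[
\chi\leq C\,(2\chi-3|\tau|+1)+b_1 .
\]
In particular there is $\delta>0$ such that, for $n$ large and $n\leq
m\leq(1+\delta)n$, no smooth manifold homotopy equivalent to
$nK3\,\#\,m(S^2\times S^2)$ has an Einstein metric, although all these
manifolds satisfy $2\chi>3|\tau|$.
\end{thm}

To our knowledge, the Hitchin--Thorpe theorem was until now the only
restriction on the homeomorphism type of a simply connected Einstein
$4$-manifold. The refinements of Gromov~\cite{Gr} and Kotschick~\cite{Ko} need
a large fundamental group, while the Seiberg--Witten obstructions of
LeBrun~\cite{LeB} and Ishida--LeBrun~\cite{IL} exclude particular smooth
structures. Stronger inequalities are known for special metrics: Noether's
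inequality gives $\chi\leq5(2\chi+3\tau)+36$ for K\"ahler--Einstein surfaces,
and Li and Sun~\cite{LS} prove $\chi\geq3|\tau|$ for toric Einstein metrics.
Theorem~\ref{top} is an inequality of Noether type which assumes neither a
complex structure nor a symmetry. Our constants are not effective, and we have
no result for manifolds which are not spin.

The proof starts from the observation of Gromov~\cite{Gr} and Gallot~\cite{Ga}
that the index $\hat A=-\tau/8$ of the Dirac operator is bounded by a multiple
of the number of unit balls needed to cover $M$. This number is not controlled
by the volume, and so the task is to show that collapsed balls contribute
little. Three things make this possible.

First, each ball contributes a bounded amount however large its curvature is,
so that we may discard the balls on which $\int|\Rm|^2$ is large. By a theorem
of Cheeger and Tian~\cite{CT}, the others are close to Einstein spaces with
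local Killing fields and isolated singular points.

Second, commuting Killing fields give a vector field with nonnegative
divergence, which is divergence-free only for parabolic Killing fields on the
product $\cH^2\times\cH^2$ of two hyperbolic planes. It comes from a stationary
form of the expanding entropy of Feldman--Ilmanen--Ni~\cite{FIN}, as adapted to
symmetry by Lott~\cite{Lo}. Related Bochner arguments for compact orbit spaces
are due to Rong~\cite{Ro}, Naber--Tian~\cite{NT} and B\"ohm--Lafuente~\cite{BL}.

Third, the shape of the orbits of two commuting Killing fields is a map to
$\cH^2$. Calderbank and Pedersen~\cite{CP} showed that for selfdual Einstein
metrics the geometry is governed by a linear equation on this plane. Without
selfduality there is no such equation, but for surface-orthogonal orbits a
Schwarz lemma survives, and it implies that the area of the orbits has no
saddle points.

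We collect the local formulae in section~\ref{local} and describe collapsed
limits in section~\ref{limits}. The conservation law is set up in
section~\ref{law}. It is applied in section~\ref{cusps} to circle fibres and to
torus fibres of bounded shape. Long thin tori escape this argument, and we deal
with them in sections~\ref{hyp} and~\ref{leaves}. In section~\ref{index} we
deform the Dirac operator along the collapsed directions, in the manner of
Atiyah--Hirzebruch~\cite{AH} and Witten~\cite{Wi}, and so prove
Theorem~\ref{main}. We end with some examples.

\section{Einstein metrics with commuting Killing fields}\label{local}

Let $\Ric=-3g$ and let $K_1,\dots,K_k$ be pointwise independent commuting
Killing fields with Gram matrix $G$. Put $u=\frac12\log\det G$, let $P$ be the
orthogonal projection onto the orbits, and let $B$ be the local quotient. We
denote by $F$ the curvature of the horizontal distribution and set
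$T=\frac12\sum_{a<b}|F(e_a,e_b)|^2$. We write $\Delta=\divg\nabla$ for the
Laplacian of $g$, so that $\Delta=\Delta_B+\nabla_{\nabla u}$ on invariant
functions $f$. The submersion formulae give
\begin{equation}\label{basic}
\ip{\nabla^2f,P}=\ip{du,df},\qquad \Delta u=3k+T .
\end{equation}
When $k=2$, the unimodular matrix $e^{-u}G$ is a map $z$ from $B$ to the
hyperbolic plane of curvature $-1$. With $\kappa$ the Gauss curvature of $B$,
the other equations read
\begin{gather}
\kappa g_B-\nabla_B^2u=(T-3)g_B+\tfrac12du^2+\tfrac12z^*g_{\cH^2},
\qquad \kappa=\tfrac14\bigl(|dz|^2-|du|^2\bigr)+\tfrac32T,\label{base}\\
T=\tfrac12e^{-3u}|Q|_z^2,\qquad\text{whence}\qquad
|d\log T+3\,du|\leq|dz|\quad\text{if }Q\neq0.\label{twist}
\end{gather}
Here $Q$ is a constant covector, whose components are the twist scalars
of~\cite[section~3]{CP}. We say that the fields are \emph{untwisted} if $Q=0$.
The tension field of $z$ with respect to $\Delta$ is $O(T)$.

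\begin{defn} The Killing fields are \emph{standard} if $S=(\nabla^2u-3P,F)$
vanishes.
\end{defn}
In this case $|du|^2=3k$, and $g$ is locally a product of two planes of
curvature $-3$. If $k=1$, the field is parabolic on one factor and
$B=\Sigma\times\R$ with $\Sigma$ hyperbolic. If $k=2$, the fields are spanned
by a parabolic field on each factor, $B$ is flat, and $z$ is constant along
$\nabla u$ and maps the level curves of $u$ to a geodesic with speed $\sqrt6$.

Near a standard solution, the components of $S$ satisfy a triangular system. We
write $\approx$ for equality up to terms at least quadratic in $S$ and its
derivatives, and $L(\cdot)$ for a linear differential expression with bounded
coefficients.

\begin{lemma}\label{lin} Let $w=3k-|du|^2$.
\begin{enumerate}
\item $\Delta w\approx6w$, $\;\nabla^2_Bu(\nabla u)=-\frac12\nabla w$ and
$\Delta_Bu\approx w$.
\item If $k=1$, let $\sigma$ be the tracefree part of $\nabla_B^2u$ along the
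level surfaces of $u$, let $\alpha=*_BF$, and let $y=\alpha(\nabla u)$. Then
\[
\nabla_{\nabla u}\sigma\approx-3\sigma+L(w),\qquad \Delta y\approx6y,\qquad
\nabla_{\nabla u}\alpha\approx-6\alpha+L(y).
\]
\item If $k=2$, split $V=dz(\nabla u)$ into its parts tangent and normal to the
image of a level curve. Then
\[
\nabla_{\nabla u}F\approx-9F,\qquad V^\top\approx L(w),\qquad
\Delta V^\perp\approx6V^\perp+L(w).
\]
\end{enumerate}
\end{lemma}
\begin{proof} (i) Use~\eqref{basic} and the Bochner formula, noting that
$|\nabla^2u|^2=|\nabla^2u-3P|^2+6|du|^2-9k$.

(ii) The Riccati identity on $B$ is
\[
\nabla_{\nabla u}\nabla^2_Bu=-\tfrac12\nabla^2_Bw-(\nabla^2_Bu)^2
-R_B(\cdot,\nabla u)\nabla u .
\]
In three dimensions the tracefree tangential part of the curvature term is
$|du|^2$ times that of $\Ric_B\approx\nabla^2_Bu+du^2-3g_B$, which gives the
first formula. The Maxwell equations say that $e^{2u}\alpha=d\varphi$ with
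$\Delta\varphi=4\ip{du,d\varphi}$. Differentiating both along $\nabla u$ gives
the other two.

(iii) These follow from~\eqref{twist}, from the off-diagonal part
of~\eqref{base}, and from the derivative along $\nabla u$ of the harmonic map
equation.
\end{proof}

\section{Collapsed limits}\label{limits}

Suppose from now on that Theorem~\ref{main} fails. Since $\chi\geq|\tau|$,
there is then a sequence $M=M_i$ of spin manifolds with $\Ric=-3g$ and a
constant $c>0$ such that
\begin{equation}\label{seq}
\chi\to\infty,\qquad \vol(M)=o(\chi),\qquad b_2=O(\chi),\qquad
|\hat A|\geq c\chi .
\end{equation}
We suppress the index $i$, take it to be large, and pass to subsequences
freely. The letter $C_0$ denotes universal constants, while $c,C$ may depend on
parameters chosen earlier, but not on $i$. ``By compactness'' refers to the
compactness of the limits described below.

Fix a maximal $1$-separated net in $M$. For $A\subseteq M$, we write $\sum_A$
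for a sum over the net points within distance $1$ of $A$, and $\#A$ for their
number. We say that $A$ is \emph{negligible} if $\#A=o(\chi)$. Set
\[
v(x)=\vol B_1(x),\qquad e(x)=\int_Me^{-7d(x,y)}|\Rm|^2(y)\,dy .
\]
The Bishop--Gromov inequality and the Gauss--Bonnet formula give
\begin{equation}\label{cheb}
\textstyle\sum_Mv=o(\chi),\qquad\sum_Me\leq C_0\chi,\qquad
\#\{e\geq\Lambda\}\leq C_0\chi/\Lambda .
\end{equation}
In particular $\{v\geq\eps_i\}$ is negligible if $\eps_i\to0$ slowly enough.

Cheeger and Tian~\cite{CT} show that there is a universal $\eps_0$ such that
$\int_{B_s(x)}|\Rm|^2\leq\eps_0$, with $s\leq1$, implies $|\Rm|\leq C_0s^{-2}$
on $B_{s/2}(x)$. No lower volume bound is needed. Let $\varrho(x)$ be the
largest such $s$, and call $B_{\varrho(x)/10}(x)$ a \emph{Whitney ball}. For
$s<1$, the set $\{\varrho\leq s\}\cap B_{10}(x)$ is covered by
$C_0\min(1+e(x),s^{-4})$ balls of radius $s$. Hence the radii $s_j$ of a
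Whitney cover of $B_{10}(x)$ with bounded overlap satisfy
\begin{equation}\label{whit}
\textstyle\sum_js_j^p\leq C_0(1+e(x))^{1-p/4}\qquad(p=1,2,3).
\end{equation}
We say that $x$ is \emph{quiet} if $e(x)$ is below a universal threshold which
forces $\varrho=1$ on $B_{200}(x)$, and \emph{loud} otherwise. There are at
most $C_0\chi$ loud net points.

\begin{defn} A \emph{model} $(X,m)$ is a limit of $(M_i,x_i)$, with
renormalized volume measure, where $v(x_i)\to0$ and $e(x_i)$ is bounded. Its
\emph{singular points} are the limits of points at which $\varrho\to0$.
\end{defn}
The singular set is discrete. Models are noncompact, because the diameter of
$M$ tends to infinity by the bound of Gromov and Gallot. They have constant
dimension~\cite{CN} and their geodesics do not branch~\cite{De}. We shall use
the cutoff functions with bounded gradient and Laplacian of~\cite{CC}, and the
convergence theory for Sobolev functions of~\cite{CC,Ho}.

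The structure near other points is given by
Cheeger--Fukaya--Gromov~\cite{CFG} (see also~\cite{Lo}). On the local cover of
a Whitney ball, the deck transformations close to the identity have generators
$\gamma_1,\gamma_2,\dots$ whose maximal displacements
$\ell_1\leq\ell_2\leq\cdots$ are the successive minima. If there is no $j$th
generator we let $\ell_j$ be the radius; the volume of the ball is then
comparable with $\prod\ell_j$. For those $j$ with $\ell_j\to0$, the fields
$K_j=\ell_j^{-1}\exp^{-1}\gamma_j$ converge smoothly to a basis of a nilpotent
algebra of Killing fields, which are independent almost everywhere and have no
common zero. Its dimension $k\in\{1,2,3\}$ is the \emph{rank} of the model.
Locally $X$ is the quotient of an Einstein ball by the limit of the deck
groups, its dimension is $d=4-k$, and $m$ is the pushforward of the volume.

For $k\leq2$ the algebra is abelian, and we normalize $u$ so that $e^{-u}m$ is
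the Riemannian volume of $X$. For $k=2$ there may be \emph{axes}, along which a
Killing field vanishes. A model of rank $2$ is \emph{balanced} if
$\ell_2/\ell_1$ stays bounded; otherwise $K_1$ is defined up to sign away from
the singular points. A model of rank $3$ is a line or a half-line.

For $x\in M$ we let $\ell_j(x)$ be the maximum of $\ell_j$ over the Whitney
balls in $B_2(x)$ of radius at least $c(e(x))$, the latter being chosen so that
such balls exist. If $k\leq2$ and $\ell_{k+1}/\ell_k$ is large, the group
generated by $\gamma_1,\dots,\gamma_k$ is the same on neighbouring balls, and
$u$, $z$, $S$ and $T$ make sense on $M$. Here we normalize $e^u$ to be the
covolume of this group. On a quiet ball on which the $K_j$ are uniformly
independent, these objects are well defined, and the formulae of
section~\ref{local} hold, up to errors $O(\ell_k)$ in every $C^p$ norm. This
follows from Taylor's formula, since $\gamma_j$ is an isometry within
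$O(\ell_j)$ of the identity.

\begin{lemma}\label{upper} Let $X$ be a model of rank $k\leq2$.
\begin{enumerate}
\item The Riemannian volume of $B_{10}(x)$ is at most $C_0(1+e(x))^{1/2}$.
\item The function $u$ is locally bounded above, uniformly in compact families
of models.
\item Singular points have capacity zero, and $\Delta u\geq3k+T$ weakly on $X$.
\end{enumerate}
\end{lemma}
\begin{proof} A Whitney ball of radius $s$ in $X$ has curvature at least
$-C_0s^{-2}$ by O'Neill's formula, hence volume at most $C_0s^d$. This gives
(i) by~\eqref{whit}. It also shows that balls about a singular point $p$ have
volume $O(s^d)$.

For (ii), suppose that $B_{5s}(p)$ contains no other singular point, and let
$q$ be a principal point within $s/4$ of $p$. As geodesics do not branch,
almost every minimizing geodesic from $q$ avoids $p$. Along such a geodesic,
let $J=e^uJ_B$ be the density of $m$ in polar coordinates. The Riccati equation
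gives $(\log J)''\leq3-((\log J_B)')^2/(d-1)$. Thus $\lambda=\log(J/t^{d-1})$
satisfies $\lambda''\leq3-2(\lambda'-u')/t$, and so
\[
(t\lambda)'\leq2u-u(q)+\tfrac32t^2 .
\]
For $t\in[2s,3s]$ we integrate this over $[t/2,t]$, where $u\leq C$, and get
$J(t)^2\leq Ce^{-u(q)}J(t/2)$. Integrating over the shell and using the
Cauchy--Schwarz inequality, we find $e^{u(q)}\leq C$. The same argument applies
to nearby models.

It follows that $m(B_s(p))=O(s^2)$, so $p$ has capacity zero. Finally, $u$ is
subharmonic across the axes, and a subharmonic function which is bounded above
extends across a set of capacity zero.
\end{proof}

A spinor on a model is a spinor on the local covers which is invariant under
the limit of the deck groups. By the Kato and Sobolev inequalities, spinors
which are bounded in $H^1$ subconverge in $L^2_{\rm loc}$ to such a spinor
$\psi$, and $|\psi|\in H^1(X)$.

\begin{lemma}\label{esa} On any model, $D\pm i$ maps $H^1$ onto $L^2$. If the
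rank is at most $2$, then $D$ is essentially selfadjoint on smooth spinors with
compact support away from the singular points.
\end{lemma}
\begin{proof} Solve $(D\pm i)\psi=\xi$ on $M$. The Lichnerowicz formula
$\|\nabla\psi\|^2=\|D\psi\|^2+3\|\psi\|^2$ allows us to pass to the limit. The
second statement follows from the first and Lemma~\ref{upper}(iii).
\end{proof}

A deck transformation close to the identity acts on spinors by a map close to
$\pm1$, and we call it \emph{periodic} if the sign is $+$. A model of rank $2$
is \emph{periodic} if $\gamma_1$ and $\gamma_2$ are; otherwise it has no
nonzero spinors. A periodic model has no axes and no reflections in its
isotropy groups, since a full rotation, or the square of a half rotation, acts
on spinors by $-1$. Its nonsingular part is therefore a surface with cone
points.

We shall say that a class of models is \emph{rare} if there is a negligible set
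$E$ such that no model with base points outside $E$ belongs to the class. It is
enough to find negligible sets $A^1\subseteq A^2\subseteq\cdots$ such that each
model in the class contains a limit point of some $A^n$. Indeed we may then
take for $E$ the $n_i$-neighbourhood of $A^{n_i}$, where $n_i\to\infty$ slowly.

\section{A conservation law}\label{law}

Fix $k\in\{1,2\}$, $\theta\in(0,1]$ and $\Lambda,\eps>0$. A \emph{$k$-domain}
is an open set $\Omega\subseteq M$ on which $e\leq\Lambda$ and $\ell_k\to0$
uniformly, and each point of which either has $\ell_{k+1}\geq\eps$, or is quiet
and has $\ell_{k+1}/\ell_k$ above a large universal constant. Points at
distance at least $20$ from $\partial\Omega$ will be called \emph{interior}. We
give $x\in\Omega$ the weight
\[
\omega(x)=v(x)\,(\ell_1\cdots\ell_k)^{-\theta}.
\]

Truncate $u$ so that it is within $t_i$ of $\log(\ell_1\cdots\ell_k)$, replace
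it by this value where $\varrho\leq1/t_i$, and let $U$ be $\theta$ times the
result. By Lemma~\ref{upper}(i) and (ii), if $t_i\to\infty$ slowly, then $U$
converges (up to constants) to $\theta u$ in $L^8$ on the ball of radius $20$
about any sequence of interior points. If the model has rank greater than $k$,
this ball is nonsingular, and $u$ refers to the first $k$ Killing fields.

Minimizing $\int4|d\sqrt\phi|^2+6\phi(\log\phi+U-1)$ over
$\sqrt\phi\in H^1_0(\Omega)$, we obtain a positive function $\phi=e^{-f}$ with
\begin{equation}\label{eqf}
2\Delta f-|df|^2+6(U-f)=0 .
\end{equation}
For a vector field $\xi$ we set
\[
I[\xi]=\int\bigl(\tfrac12|df|^2+3U\bigr)\divg(\phi\xi).
\]
Where $U$ is smooth, this is $-\int\ip{Z,\xi}$ with
$Z=\phi\nabla(\frac12|df|^2+3U)$. The Bochner formula and~\eqref{eqf} give
\begin{equation}\label{divZ}
\divg Z=\phi\bigl(|\nabla^2f|^2-3\ip{dU,df}\bigr)
+3\phi\bigl(\Delta U-\ip{dU,df}\bigr),
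\end{equation}
one term for each of the two terms of $Z$. If $U=\theta u$, then
by~\eqref{basic} the right hand side is $\phi\Gamma$, where
\[
\Gamma=|\nabla^2f-3\theta P|^2+3\theta T+9k\theta(1-\theta)\geq0 .
\]
If $\Gamma$ vanishes on an open set, then $\theta=1$ and $\Delta f$, $|df|$ are
constant. Hence $f=u+k/2$ by~\eqref{eqf}, and the Killing fields are standard.

\begin{prop}\label{flux} Let $x$ be an interior point of $\Omega$.
\begin{enumerate}
\item We have $c\,\omega(x)\leq\int_{B_{10}(x)}\phi\leq C\omega(x)$. If
$\theta=1$, the integral is at most $C_0(1+e(x))^{1/2}$, and at most
$C_0(\omega(x)+e(x))$ when $x$ is quiet.
\item If $\xi$ is supported in $B_5(x)$ and $|\xi|,|\divg\xi|\leq1$, then
$|I[\xi]|\leq C_0\int_{B_{10}(x)}\phi$.
\item If $\eta\geq0$ is supported in $B_5(x)$, with bounded gradient and
Laplacian, then along any convergent subsequence,
$\liminf I[\nabla\eta]/\omega(x)\geq\int\eta\phi\Gamma\,dm$.
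\end{enumerate}
\end{prop}
\begin{proof} (i) Equation~\eqref{eqf} says that
$4\Delta\sqrt\phi=6\sqrt\phi\,\log(\phi e^U)$. Multiply it by
$\zeta\sqrt\phi$, where $|d\log\zeta|\leq a$. We find that
$6\int\zeta\phi\log(\phi e^U)\leq a^2\int\zeta\phi$, and therefore
$\int\zeta\phi\leq C(a)\int\zeta e^{-U}$. Take $\zeta=e^{-ad(x,\cdot)}$, with
the distance measured inside $\Omega$. Since $\log\omega$ is coarsely
Lipschitz, a large $a$ gives the first upper bound. The second follows, with
$a$ universal, from Lemma~\ref{upper}(i). For the third, $\log\omega$ has a
universal Lipschitz constant on the quiet set, and the points reached through
loud points contribute at most $C_0e(x)$. For the lower bound, a small multiple
of the first Dirichlet eigenfunction of $-4\Delta+6U$ on $B_{20}(x)$ is a
subsolution.

Moser iteration now bounds $f$ (up to a constant) and $df$ on $B_{10}(x)$, and
the Bochner formula bounds $\nabla^2f$ in $L^2$. Hence $df$ subconverges in
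every $L^p$, and $\Delta f$ in $L^8$. It suffices to prove (ii) and (iii) in
the model.

(iii) The field $\phi\nabla^2f(\nabla f)$ is in $L^2$, with divergence in
$L^1$. Singular points and axes have capacity zero, so the first half
of~\eqref{divZ} holds weakly across them. The second half holds as an
inequality by Lemma~\ref{upper}(iii).

(ii) Since $\frac12|df|^2+3U=|df|^2-\Delta f+3f$, it is enough to bound
$\int\zeta^4\phi(|\nabla^2f|^2+|df|^4)$ for a cutoff function $\zeta$.
Integration by parts gives
$\int\zeta^4\phi|df|^4\leq C_0\int\zeta^4\phi|\nabla^2f|^2+C_0\int\phi$. On
the other hand $|\ip{dU,df}|\leq\sqrt2\,|\nabla^2f|$ by~\eqref{basic}, so the
first half of~\eqref{divZ} gives
$\int\zeta^4\phi|\nabla^2f|^2\leq C_0\int\zeta^3\phi|\nabla^2f|(1+|df|)$.
Young's inequality finishes the proof.
\end{proof}

Let $\eta_j$ be a partition of unity, with bounded gradients and Laplacians,
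subordinate to the balls of radius $2$ about the net points. For any function
$\vartheta$ supported in the interior of $\Omega$, we have
\begin{equation}\label{sum}
\textstyle\sum_jI[\nabla(\eta_j\vartheta)]=\sum_jI[\eta_j\nabla\vartheta].
\end{equation}
We first use this with $\theta<1$, to control error terms which arise later.

\begin{prop}\label{beta} For every $\beta>0$, $\sum_Mv^\beta=o(\chi)$.
\end{prop}
\begin{proof} Let $\beta<1$ and suppose that $\mathsf S=\sum_Mv^\beta\geq
c\chi$. By~\eqref{cheb}, the points with $v\geq\eps_i$ contribute
$o(\mathsf S)$. So do the points with $e\geq\eps_i'$, provided that
$\eps'_i\to0$ more slowly still. We discard all of these.

Take $\theta=1-\beta$, let $\Omega$ be the $1$-domain on which $\ell_2>\eps$,
and let $\vartheta$ be a cutoff function. As $\Gamma\geq c$,
equation~\eqref{sum} and Proposition~\ref{flux} give
$\sum_\Omega\omega\leq C\sum_{\partial\Omega}\omega$. The constant does not
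depend on $\eps$, because all points are quiet. Now $\omega$ is comparable with
$v^\beta(\ell_2\ell_3)^\theta$, so the right hand side is at most
$C\eps^\theta\mathsf S+o(\mathsf S)$. Letting $\eps\to0$, we see that for each
$n$ the set $\{\ell_2\geq1/n\}$ contributes $o(\mathsf S)$ to $\mathsf S$. We
may therefore assume that $\ell_2\to0$ and repeat the argument with $k=2$.
Thus all but $o(\mathsf S)$ of the sum comes from a set $A$ on which
$\ell_3\to0$ and $e\to0$.

A model based in $A$ is a nonsingular line or half-line. The centre of its
Killing algebra defines a function $u$ with $\Delta u\geq3$. Since the
curvature is bounded, $|du|$ has bounded mean on unit balls. Hence
$m(B_R)\leq Cm(B_{R+1}\setminus B_R)$, and the measure of unit balls is
unbounded. By compactness there is an $R$ such that every $x\in A$ is within
$R$ of a point $y$ with $v(y)\geq2v(x)$. So $v$ decays exponentially away from
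$\partial A$. As $A$ is a union of chains of unit balls,
$\sum_Av^\beta\leq C\sum_{\partial A}v^\beta=o(\mathsf S)$, which is absurd.
\end{proof}

\section{Product cusps}\label{cusps}

Now let $\theta=1$. There may be far more than $\chi$ nearly standard balls, so
we need to sum errors over them. Let $\|\cdot\|$ denote the $C^2$ norm on a
unit ball.

\begin{lemma}\label{L1} There is a universal $\delta_0>0$ with the following
property. Let $\cA$ be a set of quiet interior points of a $k$-domain. Suppose
that $|S|$, $|d\log\vartheta|$ and $|\Delta\log\vartheta|$ are at most
$\delta_0$ on its $10$-neighbourhood. Then
\[
\textstyle\sum_\cA\omega\vartheta\|S\|\leq
C_0\sum_{\partial\cA}\omega\vartheta\|S\|^{1/2}
+C_0\sum_\cA\omega\vartheta\ell_k .
\]
If $f_0=f-u-k/2$ also satisfies $|f_0|\leq\delta_0$ there, the same holds for
$\|S\|+\|f_0\|$.
\end{lemma}
\begin{proof} Both $e^u\Delta e^{-u}$ and $e^u\divg(e^{-u}\nabla u)$ are
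$O(\delta_0)$. Suppose $a\geq0$ satisfies $\Delta a\geq a-b$ or
$-\nabla_{\nabla u}a\geq a-b$. Multiplying by $\vartheta e^{-u}$ and a cutoff
function, we find that $\int\vartheta e^{-u}a\leq2\int\vartheta e^{-u}b$ up to
boundary terms.

Apply this to the norms of the quantities in Lemma~\ref{lin}, in the order in
which they appear. Interior estimates then control the derivatives of $w$, $y$
and $V^\perp$. For $\sigma$, $\alpha$ and $F$, we apply the same argument to
their derivatives on $B$ and use the Sobolev inequality on the local cover. All
derivatives of $S$ are bounded, so interpolation shows that the quadratic terms
are $O(\|S\|^{3/2})$ and the boundary terms are $O(\|S\|^{1/2})$. The quadratic
terms are absorbed if $\delta_0$ is small. Finally, $f_0$ is treated in the
same way, because~\eqref{eqf} reads
$2\Delta f_0-2\ip{du,df_0}-6f_0=|df_0|^2-w-2T$.
\end{proof}

\begin{prop}\label{std} Nonstandard models of rank $1$, and nonstandard
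balanced models of rank $2$, are rare. Moreover, for $k=1,2$ and each $n$, the
sum of $\min(1,\|S\|)$ over the quiet points with $\ell_{k+1}\geq1/n$ and
$\ell_k\leq n\ell_1$ is $o(\chi)$.
\end{prop}
\begin{proof} Discard the negligible set where $v$ does not tend to zero. We
choose in turn $\Lambda$ large, $\eps$ small and $\beta$ small, and let
$\Omega$ be the largest $k$-domain with these parameters. For $k=2$ we require
$\ell_2<\eps_i$ on $\Omega$, where $\eps_i\to0$ slowly.

For $k=1$ let $\vartheta=1$. For $k=2$ let $\vartheta=e^{-\beta h}$, where $h$
is a smoothing of $\log(\ell_2/\ell_1)$ with $|dh|,|\Delta h|\leq C$. On quiet
balls with $|S|\leq\delta_0$ we take $h$ to be a fixed
$\mathrm{GL}(2,\Z)$-invariant function of $z$. In~\eqref{sum} we cut off
$\vartheta$ near $\partial\Omega$. Below, $o(1)$ denotes a quantity which tends
to zero as $i\to\infty$, then $\beta\to0$, then $\eps\to0$.

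\emph{Boundary terms.} The part of $\partial\Omega$ where $e=\Lambda$ has at
most $C_0\chi/\Lambda$ net points. By Proposition~\ref{flux}(i) and (ii), each
contributes at most $C_0\Lambda^{1/2}$. The loud points with
$\ell_{k+1}\leq\eps$ number at most $C_0\chi$, and $\omega=o(1)$ next to them.
Where $\ell_{k+1}$ is comparable with $\ell_k$, we have $\omega\leq Cv^{1/2}$
if $k=1$ and $\omega\vartheta\leq Cv^\beta$ if $k=2$. Where $\ell_2=\eps_i$, we
have $\omega\vartheta\leq C\eps_i^{-2\beta}v^\beta$. By
Proposition~\ref{beta}, the boundary contributes at most
$(C_0\Lambda^{-1/2}+o(1))\chi$ in all. The same proposition gives
$\sum\omega\vartheta\ell_k=o(\chi)$ over the quiet points.

\emph{Interior terms.} Let $\cA$ be the set of quiet interior points satisfying
both hypotheses of Lemma~\ref{L1}, and $\cN$ the set of the other quiet
interior points. Consider the left hand side of~\eqref{sum}. On $\cA$ each term
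is at least $-C\omega\vartheta\ell_k$, by~\eqref{divZ}. By
Proposition~\ref{flux}(iii) and compactness, each term on $\cN$ is at least
$c\,\omega\vartheta$, and each loud term is at least $-o(1)$.

On the right hand side, the terms on $\cN$ and the loud terms are
$O(\beta\omega\vartheta)$. On $\cA$ we have
$Z=\phi(3\nabla u+\nabla^2f(\nabla f))$ and $dh(\nabla u)=O(|V|+\ell_k)$. So the
terms there are at most $C\beta\omega\vartheta(\|S\|+\|f_0\|+\ell_k)$. By
Lemma~\ref{L1}, their sum is at most
$C\beta(\chi+\sum_\cN\omega\vartheta)+o(\chi)$. The sums over $\cN$ are
absorbed by the left hand side when $\beta$ is small. We conclude that
\begin{equation}\label{gain}
\sum\nolimits_{\cN\cup\{\text{loud interior points}\}}
\max\bigl(0,I[\nabla(\eta_j\vartheta)]\bigr)
\leq\bigl(C_0\Lambda^{-1/2}+o(1)\bigr)\chi .
\end{equation}

Let $A^n$ be the set of points with $e\leq n$, $\varrho\geq1/n$,
$\ell_{k+1}\geq1/n$, $\ell_k\leq n\ell_1$ and $|S|\geq1/n$. Near such points,
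the bounds for $\phi$ in Proposition~\ref{flux}(i) depend only on $n$, and
$\vartheta\geq\frac12$. Einstein metrics are analytic, so the corresponding
terms of~\eqref{gain} are at least $c(n)$. Letting $\Lambda\to\infty$, we see
that $A^n$ is negligible, which proves the first statement.

Similarly, a point of $\cN$ with $e\leq n\omega$ contributes at least
$c(n)\omega\vartheta$ to~\eqref{gain}, and the other points have total weight
at most $C_0\chi/n$. Thus $\sum_\cN\omega\vartheta$ is an arbitrarily small
multiple of $\chi$ for suitable parameters. At the points of $\partial\cA$ next
to loud points, $\omega\vartheta\|S\|^{1/2}\to0$ outside a negligible set,
because either the model is standard or $\omega\vartheta\to0$. The second
statement now follows from Lemma~\ref{L1}.
\end{proof}

In a standard model of rank $1$, the integral curves of $\nabla u$ are
geodesics, so at most one enters a given singular point from either side. The
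flow therefore identifies a neighbourhood of that point with the product of an
orbifold disc and an interval. Note also that $\ell_3\geq c$ in any standard
model: hyperbolic $2$-orbifolds have diameter bounded below, and hyperbolic
elements of $\mathrm{GL}(2,\Z)$ have translation length bounded below.

\section{Maps to the hyperbolic plane}\label{hyp}

Proposition~\ref{std} says nothing about unbalanced models of rank $2$. Only
the periodic ones carry spinors, and we study them directly.

\begin{lemma}\label{cone} Near a singular point $p$ of a periodic model of rank
$2$, the function $|du|^2+|dz|^2+T$ is integrable with respect to area. A
punctured neighbourhood of $p$ is conformally a punctured disc, and is
asymptotic to a flat cone of angle in $(0,2\pi]$. For every Killing field $K$
of the model, $|\nabla K|/|K|=o(1/r)$, where $r=d(p,\cdot)$.
\end{lemma}
\begin{proof} From a small neighbourhood of $p$ remove $B_s(p)$, together with
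at most $C_0$ Whitney balls covering its boundary, and let $N_s$ be the outer
part of what remains. By Hessian comparison on these balls, the total geodesic
curvature of $\partial N_s$ is bounded below. Hence
\begin{equation}\label{GB}
\textstyle\int_{N_s}\kappa\leq2\pi\chi_{\rm orb}(N_s)+C\leq C .
\end{equation}
On the other hand, \eqref{basic} and~\eqref{base} give
\begin{equation}\label{pos}
\kappa-\Delta_Bu=\tfrac14|dz|^2+\tfrac34|du|^2+\tfrac12T-6 .
\end{equation}
Integrate this against the square of a cutoff function at scale $s$. Since
$B_{2s}(p)$ has area $O(s^2)$, the first statement follows. Then $\kappa$ is
integrable, and~\eqref{GB} bounds the topology. Each end at $p$ is parabolic,
because of the area bound, and there is only one, because geodesics do not
branch.

Write the metric as $e^{2\nu}(dt^2+d\varphi^2)$ on a half-cylinder. Solve
$\Delta b=1$ on a small ball about $p$, so that $|db|$ is small.
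By~\eqref{pos}, $\nu+u-12b$ is superharmonic. Its mean over circles is
therefore concave in $t$. It is unbounded below, as the area is finite and
$u\leq C$, so it decreases linearly. The mean of $u$ is $o(t)$, so that of
$\nu$ decreases linearly too. Since $\kappa$ is integrable, the end is
asymptotic to a cone of positive angle (cf.~\cite{Hu}). The angle is at most
$2\pi$ because geodesics do not branch. The last statement follows by rescaling
the Whitney balls near $p$, on which the integral of $|du|^2+|dz|^2+T$ tends to
zero.
\end{proof}

In a standard model, $\nabla u$ and $dz$ are parallel. So the cone angle is
$2\pi$, and the monodromy of the Killing fields around $p$ is $\pm1$. In an
unbalanced model the monodromy is $\pm$ a unipotent matrix.

\begin{lemma}\label{mono} Periodic models of rank $2$ with a singular point of
monodromy other than $\pm1$ are rare.
\end{lemma}
\begin{proof} By Proposition~\ref{std} we may suppose that
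$\ell_2/\ell_1\geq n$, with $n$ as large as we like. A small circle about the
point gives a domain $W\subseteq M$ whose boundary is a torus bundle with
monodromy $\pm\bigl(\begin{smallmatrix}1&N\\0&1\end{smallmatrix}\bigr)$. Here
$|N|\geq cn$, and the constants are uniform if the circle, the energy and the
limiting monodromy range over a compact family. The integral of the Pontryagin
form over $W$ is bounded. On $\partial W$, whose volume tends to zero, the
Levi-Civita connection differs by a bounded form from the flat connection of
the torus bundle. The signature defect of this bundle is $\pm N/3+O(1)$
\cite{At}. Hence $|\tau(W)|\geq cn-C$. There are at most $b_2(M)/(cn-C)$
disjoint such domains, and $b_2=O(\chi)$.
\end{proof}

We call a model \emph{tame} if it belongs to none of the rare classes of
Proposition~\ref{std} and Lemma~\ref{mono}. A singular point of monodromy $-1$
will be called \emph{reversing}. Since the monodromy fixes $Q$, a model with a
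reversing point is untwisted.

\begin{prop}\label{saddle} Let $X$ be a tame, periodic, untwisted model of rank
$2$.
\begin{enumerate}
\item $|du|^2\leq6$ and $|dz|^2\leq6$, so that $|\kappa|,|\nabla_B^2u|\leq C_0$.
\item $\nabla_B^2u\geq\frac34g_B$ wherever $|du|\leq1$.
\item Cone points and reversing points are minima of $u$.
\item If $\ell_3(x)$ is small, the descending gradient line of $u$ from $x$
either ends at a minimum or has $\ell_3\to0$. Along the ascending line,
$\ell_3$ is eventually bounded below, independently of $x$.
\end{enumerate}
\end{prop}
\begin{proof} Near a singular point, $e^u$ is a bounded solution of
$\Delta_Be^u=6e^u$. So $u$ extends to a solution of $\Delta u=6$, and is
Lipschitz. The map $z$ is single-valued and has finite energy, so it extends as
a weighted harmonic map of the conformal disc. The cone angle is at most $2\pi$
and $\kappa$ is bounded below, so $|dz|$ is bounded. By~\eqref{base} and the
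Bochner formula, both $a=\frac12|du|^2$ and $a=\frac12|dz|^2$ satisfy
$\Delta a\geq2a^2-6a$. This holds weakly across the singular points, and Yau's
maximum principle~\cite{Y} gives (i). Part (ii) follows, because
by~\eqref{base},
\[
\nabla_B^2u\geq\bigl(3-\tfrac14|dz|^2-\tfrac34|du|^2\bigr)g_B .
\]

At a point of cone angle less than $2\pi$, the Lipschitz field $\nabla u$
vanishes, so the point is a minimum. Near a reversing point of angle
$2\pi\alpha$, the operator $D$ is, up to bounded terms, the Dirac operator of
$B$ twisted by flat line bundles with holonomy $\pm i$. Its operator on the
link has eigenvalues $\pm1/4\alpha$. Essential selfadjointness on a cone
requires that there be no eigenvalue in $(-\frac12,\frac12)$. Hence
$\alpha\leq\frac12$ by Lemma~\ref{esa}, which proves (iii).

If $\ell_3(x)$ is small, the level curve through $x$ is a short circle. Away
from a minimum, its length is comparable with $\int|du|$. This integral is
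nondecreasing in $u$, since $\Delta_Bu=6-|du|^2\geq0$. If it had a small
positive limit in either direction, we would obtain a limiting solution with
$|du|^2=6$. That solution would be standard, by the Bochner formula, and its
monodromy would be hyperbolic with small translation length. This is
impossible, so (iv) follows.
\end{proof}

We measure the twist near $x$ by $\Theta(x)$, the maximum of $T$ on the Whitney
balls used to define $\ell_j(x)$. Given $\Lambda$ and a small $\eps$, a
\emph{neck} is a connected set on which $e\leq\Lambda$ and $\ell_3\leq\eps$. It
is locally close to an interval.

\begin{lemma}\label{neck} Given $\Lambda$, let $\eps$ be small. For every
$\delta>0$ there is an $R$ with the following property. If a point $x$ with
$\ell_3(x)=\eps$, in a periodic model of rank $2$, is at one end of a neck of
length at least $R$, then $\Theta(x)\leq\delta$ and $u$ decreases into the
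neck.
\end{lemma}
\begin{proof} Let $t$ be arclength along the neck. The flux of $\nabla u$ with
respect to $m$ increases with $t$. We claim that over any sufficiently long
stretch on which it is positive, $u$ increases at mean rate at least $1.9$, the
map $z$ moves at mean speed at most $2.5$, and $\log\ell_3$ increases at a mean
rate $c>0$.

Let $\eps\to0$, so that the neck converges to a line with measure $m(t)dt$. The
Riccati equation along a long minimizing geodesic bounds $u'$, $z'$ and
$\sqrt T$ in $L^2_{\rm loc}$, so these functions pass to the limit. Write
$p=u'$, $H=m'/m$ and $a=H-p$, so that $a$ is the growth rate of the
circumference of the neck. Then $|H|\leq3$ and, weakly,
\[
(mp)'\geq6m,\qquad H'\leq3-a^2-\tfrac12p^2-\tfrac12|z'|^2-T .
\]
If $p>0$, the first inequality gives $p\geq2$ and $(\log p)'\geq6/p-H$. Denote
means over long intervals by a bar. Up to errors which tend to zero with the
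length, we have $\overline{p^2}\leq6$, $\overline{|z'|^2}\leq6$ and
$\bar a\geq6/\bar p-\bar p\geq0$. If $\bar a$ were not bounded away from zero,
a further limit would contain a nonsingular interval with $a=z'=T=0$ and
$p=\sqrt6$. By the Einstein equation, its orbits would have Ricci eigenvalues
$(-3,0,0)$. This does not happen for a nilpotent group, and the claim follows.

Now orient $t$ away from $x$. If the flux were positive at distance $R'$, then
$\ell_3$ would grow exponentially from there on, which is impossible when
$R\gg R'$. So the claim applies in the opposite direction over the length $R'$.
By~\eqref{twist}, $\Theta(x)\leq Ce^{-R'}$.
\end{proof}

\section{Counting necks and reversing points}\label{leaves}

For the rest of the proof we fix a large $\Lambda$, and say that a set is
\emph{small} if it has at most $C_0\chi/\Lambda$ net points. Choose a small set
$\cB$, containing a large neighbourhood of $\{e\geq\Lambda\}$, such that every
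sequence of points outside $\cB$ subconverges to a tame model.

Let $\cZ$ be the union of those components of $\{\ell_3<\eps\}\setminus\cB$
which have length at least $R$ or touch $\cB$. An end of such a component
either lies on $\cB$, or is a \emph{mouth}, where $\ell_3=\eps$, or is a
\emph{tip}, where $M$ closes up. The model at a mouth is not standard, so it is
unbalanced of rank $2$. By compactness $\ell_3\geq c$ outside $\cB\cup\cZ$, so
the models there have rank at most $2$.

\begin{prop}\label{count} If $\eps$ is small and $R$ is large, the periodic
mouths form a small set. There is also a small set such that no periodic model
based outside its union with $\cZ$ has a reversing point within distance $100$
of the base point.
\end{prop}
\begin{proof} The components touching $\cB$ have a small set of mouths. Call a
periodic mouth of any other component of $\cZ$ a \emph{seed}. We also choose a
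seed near each reversing point, for the models in a given compact family. It
suffices to bound the number of seeds by $C_0\#\cB$, independently of this
family, since we can then exhaust all models by a diagonal argument. The idea
is that the basins of different seeds cannot merge, as $u$ has no saddles, and
so each basin must reach $\cB$.

Let $U$ be the function of section~\ref{law} with $k=2$ and $\theta=1$,
averaged over balls of small fixed radius. Let $\cY$ be the set of points
outside $\cB$ at which $\gamma_1$ and $\gamma_2$ are periodic and
\begin{equation}\label{three}
\ell_3>\eps,\qquad\Theta<\delta,\qquad\ell_2<\delta' .
\end{equation}
If $\delta'\ll\delta\ll\eps$, then on any fixed ball about a point of $\cY$,
the function $U$ is uniformly close to the function $u$ of a model as in
Proposition~\ref{saddle}. We choose $R$ after $\delta$, so that by
Lemma~\ref{neck} the same is true near a seed, and $\Theta\ll\delta$ there.

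By parts (i)--(iii) of Proposition~\ref{saddle}, there are universal
$r,\eta>0$ with the following property. Suppose that $u(x)\leq s+2\eta$ and
that $\{u\leq s\}$ meets $B_r(x)$. Then $\{u\leq s\}$ meets $B_{r/10}(x)$, and
its part in $B_r(x)$ is connected within its part in $B_{10r}(x)$.

For a seed $p$, delete the part of the neck below $p$ if $p$ is a mouth. Let
$\Omega_s(p)$ be the set of points joined to $p$ by a chain in $\{U\leq s\}$
with steps at most $r/5$. For $s-U(p)$ bounded, this set is described by the
model at $p$. By Proposition~\ref{saddle}(iv), its points above a certain level
$s_0$ satisfy~\eqref{three} with room to spare. Suppose that $\Omega_s(p)$
stays at distance at least $1$ from $\cB$, and that its part above $s_0$ lies
in $\cY$. Induction along a chain then gives
\begin{equation}\label{grow}
\Omega_{s+\eta}(p)\subseteq B_{r/2}\bigl(\Omega_s(p)\bigr),\qquad
\Omega_{s+\eta}(p)\cap\{U\leq s\}=\Omega_s(p).
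\end{equation}
Thus $\Omega_s(p)$ grows gradually. It contains every descending path which
starts in it, down to the level of $p$, and it contains no other minimum.

We claim that $\Omega_s(p)$ does not leave $\cY$ before it comes near $\cB$.
Otherwise it contains a point $x$, far above $s_0$, at which one of the
inequalities~\eqref{three} is within a bounded factor of equality. In each case
there is a path of bounded length from $x$, inside $\{U\leq U(x)\}$, which
either ends at a minimum or violates that inequality. This is a contradiction.
The path is found as follows.
\begin{itemize}
\item For $\ell_3$, use Proposition~\ref{saddle}(iv).
\item For $\Theta$, follow the descending gradient line. If $|du|\leq1$ at some
point, the line reaches a minimum within a further length $4/3$.
Otherwise~\eqref{twist} shows that $\log T$ increases at a rate close to
$3-\sqrt6$ or more.
\item For $\ell_2$, the model at $x$ has rank $1$, so it is $\Sigma\times\R$.
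First descend along $\R$, and then move towards the thick part of $\Sigma$.
\end{itemize}
The lengths of these paths are bounded by compactness.

Since $U$ has no maximum in $\cY$, each seed $p$ has a region $\Omega_s(p)$
which comes within distance $2$ of $\cB$. Suppose the regions of two seeds
contain points within $r/5$ of each other. Then the regions share a point, and
by~\eqref{grow} the higher seed lies in the region of the lower one. It cannot
lie above $s_0$, so the two seeds mark the same mouth or reversing point. Hence
at most $C_0$ regions come near any one net point of $\cB$.
\end{proof}

\section{Localizing the index}\label{index}

We now add to a multiple of the Dirac operator a bounded endomorphism which
makes it invertible away from a small set. Its size is set by a large universal
constant $\mu$. We enlarge $\cB$ by the sets of Proposition~\ref{count}, and by
three more sets below. It will remain small.

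\begin{lemma}\label{oneD} Let $X$ be a model of rank $3$, with arclength $t$.
\begin{enumerate}
\item If $\psi$ is supported in a unit ball at distance at least $10$ from the
end of $X$, then $\|(D\pm\mu\,dt\cdot)\psi\|\geq C_0^{-1}\mu\|\psi\|$.
\item If one nonsingular interval of $X$ carries nonzero spinors, then all do.
\end{enumerate}
\end{lemma}
\begin{proof} Let $A$ be the second fundamental form of the orbits and $H$ its
trace. Since $H'\leq3-|A|^2$ weakly, $A$ is bounded in $L^2(dt)$ by a universal
constant. The Gauss equation bounds the structure constants of the orbits by
$C_0(1+|A|)$. Hence an invariant spinor satisfies
\[
\bigl|\,|\psi|'\pm\mu|\psi|\,\bigr|\leq C_0(1+|A|)|\psi|
+|(D\pm\mu\,dt\cdot)\psi| .
\]
As $|\psi|$ is continuous across singular points, Gronwall's inequality gives
(i).

For (ii), suppose that an interval with spinors meets one without at $t_0$, and
let $\xi$ be supported in the former. Then $(D\pm i)^{-1}\xi$ vanishes at
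$t_0$, and so it vanishes between $t_0$ and the support of $\xi$. The two
resolvents, obtained as limits in Lemma~\ref{esa}, are adjoint. So they also
vanish on the other side of the support, for every $\xi$. This is impossible
for an ordinary differential equation.
\end{proof}

For $\eps$ small, (i) holds on $\cZ$ by compactness, with $dt$ the differential
of local distance functions. By (ii), on a component with a nonperiodic mouth,
all unit balls have first Dirichlet eigenvalue of $D^2$ as large as we please.
The tips of the other components form a small set, which we add to $\cB$.

\subsection*{Line fields}
Outside $\cB\cup\cZ$ we use Clifford multiplication by a collapsed direction.
Where $\ell_2/\ell_1$ is large, this is the line spanned by $K_1$. Elsewhere
the model is standard of rank $2$. An orientation $o$ of the orbits then
orients the level curves of $u$, and we let $E_o$ be the expanding eigenline of
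the geodesic traced by $z$.

Let $y$ be the height of $z$ in the usual fundamental domain of the modular
group. Where $y\geq2$, let $\xi$ be the greatest height of the present
excursion of the geodesic. In a standard model $\xi$ is locally constant. Where
$\xi$ is bounded, its oscillation on a quiet ball is $O(\|S\|+\ell_2)$, and on
a loud ball it is $o(1)$. By Propositions~\ref{beta} and~\ref{std} and the
coarea inequality, there is $\xi_0\in[100,200]$ for which $\{\xi=\xi_0\}$ is
negligible. On excursions with $\xi>\xi_0$, we turn $E_o$ into the line of
$K_1$ as $y$ goes from $2$ to $3$. The angle is close to $0$ or to a right
angle, and in the second case we turn in the direction $o$. This defines line
fields $E_o$ which coincide with the line of $K_1$ where $\ell_2/\ell_1$ is
large.

We shall switch off the deformation in the nonperiodic region. Let
$\lambda\ll1/\mu$ be a universal constant. Define $\zeta=0$ where $\gamma_1$ is
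not periodic. Where $\gamma_1$ is periodic but $\gamma_2$ is not, let $\zeta$
be a cutoff function equal to $0$ for $\ell_2\leq\lambda$ and to $1$ for
$\ell_2\geq2\lambda$. Let $\zeta=1$ elsewhere. The transition takes place in
models $\Sigma\times\R$, whose singular points are removable, and there we
measure $\ell_2$ on unit balls. Wherever $\zeta<1$, spinors change sign along a
loop of length $O(\lambda)$, so $\|D\psi\|\geq c\lambda^{-1}\|\psi\|$ for
$\psi$ supported in a unit ball, with $c$ universal.

We make one exception. A one-sided closed geodesic of $\Sigma$ reverses $K_1$,
and we do not want the transition to cross it. Its length varies by
$O(\|S\|+\ell_1)$ on a quiet ball, so, as before, there is a value
$\lambda_0\ll\lambda$, bounded below universally, which this length takes only
on a negligible set. We put $\zeta=1$ on the collars of one-sided geodesics
longer than $\lambda_0$ on which $\gamma_1$ is periodic. We add both negligible
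level sets to $\cB$.

\subsection*{The scale of the deformation}
Let $\cP$ be the set of points outside $\cB\cup\cZ$ at which $\gamma_1$ and
$\gamma_2$ are periodic and $\ell_2\leq\lambda$. Given $r_2\ll r_1\ll1$, we
regard the line fields as zero on $\{\varrho\leq r_2\}$. Let $r(x)$ be the
larger of $r_1$ and the supremum of those $r\leq1$ such that:
\begin{itemize}
\item $r\leq d(x,y)+\varrho(y)$ for all $y\in\cP$;
\item on $B_r(x)\cap\{\zeta>0\}$ the line fields are single-valued, orientable
and $1/r$-Lipschitz, and the Killing fields tangent to them satisfy
$|\nabla K|\leq|K|/r$.
\end{itemize}
Say that $B_r(x)$ is \emph{admissible} if the line fields have unit sections
$Y$ on it, and
\begin{equation}\label{gap}
\bigl\|(D\pm i\mu r^{-1}Y\cdot)\psi\bigr\|\geq\tfrac12\mu r^{-1}\|\psi\|
\end{equation}
for all $\psi$ supported in $B_{r/2}(x)$.

\begin{lemma}\label{adm} For suitable $r_1$ and $r_2$, the ball $B_{r(x)}(x)$
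is admissible whenever it lies in $\{\zeta=1\}\setminus\cZ$ and $x$ is outside
a small set. The radii $r_j$ of a cover of a unit ball outside $\cB$ by balls
$B_{r(x)/10}(x)$, with bounded overlap, satisfy $\sum r_j\leq
C_0\Lambda^{3/4}$.
\end{lemma}
\begin{proof} A sequence of spinors violating~\eqref{gap} is bounded in $H^1$.
So it suffices to prove the inequality in the models, with $3/4$ in place of
$1/2$. The set $\{\varrho\leq r_2\}$ is harmless for $r_2$ small, by the
Sobolev inequality. Spinors on a model are invariant, so
$|\nabla_Y\psi|\leq C_0|\psi||\nabla K|/|K|$. The square of the left hand side
of~\eqref{gap} is therefore at least
\[
\|\nabla\psi\|^2+(\mu^2r^{-2}-3)\|\psi\|^2
-C_0\mu r^{-1}\int\bigl(|\nabla Y|+|\nabla K|/|K|\bigr)|\psi|^2 .
\]
This proves admissibility when $r(x)>r_1$.

Next we claim that in any one model, all sufficiently small balls near the base
point are admissible. At a singular point $p$, the line fields are orientable,
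because $p$ is not reversing. The integrand is $o(1/d(p,\cdot))|\psi|^2$ by
Lemma~\ref{cone}. The claim now follows from the inequality
$\int|\psi|^2/d(p,\cdot)\leq C\|\nabla\psi\|\,\|\psi\|$ on a cone.

Let $A_n$ be the set of net points near an inadmissible ball of radius $1/n$.
For $n$ large these points are loud, so there are at most $C_0\chi$ of them.
Pass to a subsequence along which $\#/\chi$ converges for every Boolean
combination of the $A_n$. If $\lim\#A_n/\chi\geq1/\Lambda$ for all large $n$,
then by Fatou's lemma there would be a sequence of points which eventually lies
in $A_n$, for each of infinitely many $n$. Its model would contradict the
claim. So some $A_n$ is small, and we take $r_1=1/n$.

For the last statement, it suffices by~\eqref{whit} to show that
$\sum r_j\leq C_0s$ on a Whitney ball of radius $s$ in a periodic unbalanced
model. If the model is untwisted, $|\nabla K|/|K|$ and $\kappa$ are bounded.
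Then $r\ll s$ only on thin cylinders of circumference about $r$, and the bound
follows.

If the model is twisted, the monodromy fixes $Q$, so a loop reversing $K_1$ is
one-sided. By~\eqref{GB} and~\eqref{pos}, applied to the Whitney ball, the
number of cross-caps and the integral of $|\kappa|+|du|^2+|dz|^2+T$ are at most
$C_0$. Suppose that $|K_1|/|\nabla K_1|=t\ll s$ at some point. At scale $t$ the
local cover is nearly flat, and $K_1$ is a screw motion whose axis is nearby.
If the base does not collapse at this scale, the above integral is at least $c$
there. If it does, the base is close to a half-line, whose end carries a
cross-cap or curvature at least $c$. So there are at most $C_0$ balls of each
dyadic size, and the bound follows again.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{main}}] Add the small set of
Lemma~\ref{adm} to $\cB$. Cover $M$ by balls $B_j$ of radius $r_j=r(x_j)/10$
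with bounded overlap, where $r$ is extended to a Lipschitz function on $M$.
Choose $\chi_j$ supported in $B_j$ with $\sum\chi_j^2=1$ and
$|d\chi_j|\leq C_0/r_j$. Colour the balls with $C_0$ colours so that
intersecting balls have different colours, and let $\sigma_j$ be anticommuting
Hermitian involutions of a fixed vector space, indexed by the colours.

On each $B_j$ where the line fields are used, choose unit sections $Y_{j,o}$ of
$E_o$. If $B_j$ meets the region where the two lines coincide, choose sections
which agree there. Where the lines differ, choose also an orientation $o_j$ of
the orbits. Put
\[
\Phi=\frac{i\mu\zeta}{r}\sum_o\Bigl(\sum_j\chi_jY_{j,o}\otimes\sigma_j\Bigr)
\otimes\frac12\Bigl(1+\sum_j\chi_j\frac{o}{o_j}\,\sigma_j\Bigr).
\]
The orientations drop out where the sections agree, so $\Phi$ is a well defined
odd endomorphism of the sum of $N$ copies of the spinor bundle, with $N$
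universal. On $B_j$, a gauge transformation with derivative at most $C_0/r_j$
makes it a direct sum of operators $\pm i\mu\zeta r^{-1}Y\cdot$.

On $\cZ$, let $\Phi$ be $\mu\,dt\cdot$ on positive spinors and its adjoint on
negative spinors. On the components with a nonperiodic mouth, let $\Phi=0$
instead.

Finally, around each net point of $\cB$ we choose a sphere of radius between
$20$ and $21$, and set $\Phi=0$ inside it. By Lemma~\ref{adm}, we can choose
the sphere to meet at most $C_0\Lambda^{3/4}$ of the balls $B_j$ on which
$\Phi$ was defined. Inside the spheres we change the cover, letting the radii
grow linearly up to $1/10$ with the distance from the boundary of their union.
The same averaging over the radius of the sphere bounds the number of these new
balls. Let $J$ be the set of balls which meet the spheres or lie inside them.
Then
\[
|J|\leq C_0\Lambda^{3/4}\,\#\cB\leq C_0\Lambda^{-1/4}\chi,
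\]
and $|\Phi|\leq C_0/r_j$ on every ball.

The operator $\cD=D+\Phi$ has index $N\hat A$. For $j\notin J$ and $\psi$
supported in $B_j$, we have $\|\cD\psi\|\geq\mu\|\psi\|/C_0r_j$, with a
constant independent of $\mu$. This follows from Lemma~\ref{oneD} on $\cZ$,
from Lemma~\ref{adm} where $\zeta=1$, and from the choice of $\lambda$
elsewhere. If $\cD\psi=0$, then $\cD(\chi_j\psi)=d\chi_j\cdot\psi$, and so
\[
\textstyle\sum_j\|\cD(\chi_j\psi)\|^2\leq C_0\sum_jr_j^{-2}\|\chi_j\psi\|^2 .
\]
For $\mu$ large, the terms with $j\notin J$ on the right are absorbed by the
left. Hence $\psi\mapsto(\chi_j\psi)_{j\in J}$ is injective on $\ker\cD$. By
the Lichnerowicz formula, its image satisfies
\[
\textstyle\sum_{j\in J}\|\nabla(\chi_j\psi)\|^2\leq
C_0\sum_{j\in J}r_j^{-2}\|\chi_j\psi\|^2 .
\]
Kato's inequality and the heat kernel bound for $\Ric\geq-3g$ show that
$\nabla^*\nabla$ has at most $C_0$ Dirichlet eigenvalues below $C_0r_j^{-2}$ on
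$B_j$, however large the curvature or small the volume. Therefore
\[
|\hat A|\leq\dim\ker\cD\leq C_0|J|\leq C_0\Lambda^{-1/4}\chi .
\]
For $\Lambda$ large this contradicts~\eqref{seq}.
\end{proof}

\section{Examples}

The manifold $X_{n,m}=nK3\,\#\,m(S^2\times S^2)$ is simply connected and spin,
with
\[
\chi=22n+2m+2,\qquad\tau=-16n,\qquad2\chi-3|\tau|=4(m-n+1).
\]
The strict Hitchin--Thorpe inequality holds exactly when $m\geq n$. These
numbers and the spin condition are homotopy invariants. So if any smooth
manifold homotopy equivalent to $X_{n,m}$ is Einstein, then
$22n+2m+2\leq C(4(m-n)+5)$. This proves the last statement of
Theorem~\ref{top}. For instance, $n(K3\,\#\,S^2\times S^2)$ has no Einstein
metric, in any smooth structure, once $n$ is large.

Let us end with three remarks on the hypotheses and the conclusion.
\begin{enumerate}
\item The linear rate in Theorem~\ref{top} cannot be improved. There are
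infinitely many simply connected spin Horikawa surfaces with ample canonical
bundle. They are K\"ahler--Einstein and satisfy $\chi=5(2\chi+3\tau)+36$, so
$C\geq5$.
\item The Einstein equation cannot be replaced by a bound on the Ricci
curvature. The spin elliptic surfaces $E(2n)$ have $\hat A=2n$, and their
volume collapses with bounded Ricci curvature~\cite{LeB2}.
\item Long standard regions do occur. If $\Sigma$ is a hyperbolic surface with
a geodesic whose length tends to zero, then $\Sigma\times\Sigma$ has fixed
volume and fixed Euler characteristic. It nevertheless contains arbitrarily
many nearly standard balls of ranks $1$ and $2$. This is why the index has to
be localized in section~\ref{index}, and cannot simply be bounded by counting
balls.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{At} M.~F. Atiyah, \textit{The logarithm of the Dedekind
$\eta$-function}, Math. Ann. \textbf{278} (1987).
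\bibitem{AH} M.~F. Atiyah and F. Hirzebruch, \textit{Spin-manifolds and group
actions}, in: Essays on Topology and Related Topics, Springer (1970).
\bibitem{BL} C. B\"ohm and R.~A. Lafuente, \textit{Non-compact Einstein
manifolds with symmetry}, J. Amer. Math. Soc. \textbf{36} (2023).
\bibitem{CP} D.~M.~J. Calderbank and H. Pedersen, \textit{Selfdual Einstein
metrics with torus symmetry}, J. Differential Geom. \textbf{60} (2002).
\bibitem{CC} J. Cheeger and T.~H. Colding, \textit{Lower bounds on Ricci
curvature and the almost rigidity of warped products}, Ann. of Math.
\textbf{144} (1996); \textit{On the structure of spaces with Ricci curvature
bounded below I--III}, J. Differential Geom. \textbf{46} (1997), \textbf{54}
(2000).
\bibitem{CFG} J. Cheeger, K. Fukaya and M. Gromov, \textit{Nilpotent structures
and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. \textbf{5}
(1992).
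\bibitem{CT} J. Cheeger and G. Tian, \textit{Curvature and injectivity radius
estimates for Einstein $4$-manifolds}, J. Amer. Math. Soc. \textbf{19} (2006).
\bibitem{CN} T.~H. Colding and A. Naber, \textit{Sharp H\"older continuity of
tangent cones for spaces with a lower Ricci curvature bound and applications},
Ann. of Math. \textbf{176} (2012).
\bibitem{De} Q. Deng, \textit{H\"older continuity of tangent cones in
$\mathrm{RCD}(K,N)$ spaces and applications to nonbranching}, Geom. Topol.
\textbf{29} (2025).
\bibitem{FIN} M. Feldman, T. Ilmanen and L. Ni, \textit{Entropy and reduced
distance for Ricci expanders}, J. Geom. Anal. \textbf{15} (2005).
\bibitem{Ga} S. Gallot, \textit{In\'egalit\'es isop\'erim\'etriques, courbure
de Ricci et invariants g\'eom\'etriques II}, C. R. Acad. Sci. Paris
\textbf{296} (1983).
\bibitem{Gr} M. Gromov, \textit{Volume and bounded cohomology}, Publ. Math.
IH\'ES \textbf{56} (1982).
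\bibitem{Hi} N.~J. Hitchin, \textit{Compact four-dimensional Einstein
manifolds}, J. Differential Geom. \textbf{9} (1974).
\bibitem{Ho} S. Honda, \textit{Ricci curvature and $L^p$-convergence}, J. reine
angew. Math. \textbf{705} (2015).
\bibitem{Hu} A. Huber, \textit{On subharmonic functions and differential
geometry in the large}, Comment. Math. Helv. \textbf{32} (1957).
\bibitem{IL} M. Ishida and C. LeBrun, \textit{Spin manifolds, Einstein metrics,
and differential topology}, Math. Res. Lett. \textbf{9} (2002).
\bibitem{Ko} D. Kotschick, \textit{Entropies, volumes, and Einstein metrics},
arXiv:math/0410215.
\bibitem{LeB} C. LeBrun, \textit{Four-manifolds without Einstein metrics},
Math. Res. Lett. \textbf{3} (1996).
\bibitem{LeB2} C. LeBrun, \textit{Kodaira dimension and the Yamabe problem},
Comm. Anal. Geom. \textbf{7} (1999).
\bibitem{LS} M. Li and S. Sun, \textit{Compact toric Einstein four-manifolds},
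arXiv:2610.10425.
\bibitem{Lo} J. Lott, \textit{Dimensional reduction and the long-time behavior
of Ricci flow}, Comment. Math. Helv. \textbf{85} (2010).
\bibitem{NT} A. Naber and G. Tian, \textit{Geometric structures of collapsing
Riemannian manifolds II}, J. reine angew. Math. \textbf{744} (2018).
\bibitem{Ro} X. Rong, \textit{A Bochner theorem and applications}, Duke Math.
J. \textbf{91} (1998).
\bibitem{Th} J.~A. Thorpe, \textit{Some remarks on the Gauss--Bonnet integral},
J. Math. Mech. \textbf{18} (1969).
\bibitem{Wi} E. Witten, \textit{Supersymmetry and Morse theory}, J.
Differential Geom. \textbf{17} (1982).
\bibitem{Y} S.-T. Yau, \textit{Harmonic functions on complete Riemannian
manifolds}, Comm. Pure Appl. Math. \textbf{28} (1975).
\end{thebibliography}
\end{document}
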